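\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cE}{\mathcal E}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\prf}{\smallskip\noindent{\sl Proof:}\ }
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\medskip}

\begin{document}

\title{Mass Generation in the Planar Limit\\ of the Principal Chiral Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $SU(N)$ and $U(N)$ principal chiral models on the square
lattice. At every value of the 't~Hooft coupling $\lambda$ the two-point
function is shown to decay exponentially, with a rate and a prefactor
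independent of $N$. The mass therefore survives the planar limit. At weak
coupling it lies between $e^{-C/\lambda}$ and $e^{-c/\lambda}$. The decay
follows from a bound for nearest-neighbour models with compact spins and compact
semisimple symmetry, whose constants do not depend on the symmetry group. The
proof rests on Ward identities and uses no expansion in $1/N$.
\end{abstract}

\section{Introduction}

The subject of this paper is the two-dimensional Euclidean nonlinear
$\sigma$-model with a matrix field, known as the principal chiral model. On the
unit lattice $\Z^2$ its action is
\begin{equation}\label{act}
S=\frac{N}{2\lambda}\sum_{\langle xy\rangle}\Tr\,(U_x-U_y)^*(U_x-U_y),
\qquad U_x\in SU(N)\ \mbox{ or }\ U(N).
\end{equation}
The limit $N\to\infty$ at fixed $\lambda$ is the planar limit of 't~Hooft [1].
Like four-dimensional Yang--Mills theory, the model is asymptotically free, and
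its perturbation series reduces in this limit to a sum over planar graphs. This
has made it the standard test case for mass generation in gauge theories [2].
The field $U$ is expected to be massive for all $\lambda$, also at $N=\infty$,
with a mass $m\sim\lambda^{-1/2}e^{-4\pi/\lambda}$ at weak coupling [3].

For vector fields the corresponding large $N$ statement was proven by
Kupiainen [4] on the lattice and by Kopper [5] with a smooth ultraviolet cutoff.
In that case the field can be integrated out, the theory at $N=\infty$ is
Gaussian, and $1/N$ is the small parameter of the proof. The planar limit of
(\ref{act}) is not Gaussian, and no such starting point is known for it.

We prove that for all $\lambda>0$, all $N\ge2$ and every Gibbs state $\omega$,
\begin{equation}\label{main}
\Bigl|\frac1N\,\omega(\Tr U_x^*U_y)\Bigr|\le e^{16}\,e^{-|x-y|/\xi},
\qquad \xi= e^{C(1+1/\lambda)},
\end{equation}
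where $C$ is an absolute constant. The form of $\xi$ cannot be improved: for
small $\lambda$ the mass satisfies
\begin{equation}\label{two}
e^{-C/\lambda}\le m\le e^{-c/\lambda},\qquad 2\le N\le\infty .
\end{equation}
Only the lower bound is new here, since the upper one is a consequence of the
infrared bound. The estimate (\ref{main}) is a special case of the Theorem in
Sect.~4.3. It treats any compact semisimple group $G$ and any smooth
$G$-invariant nearest-neighbour interaction whose Hessian is at most $\beta$
times the Killing form, $\beta\ge1$. All correlations outside the singlet sector
then decay on the length $e^{C\beta}$, and $C$ does not depend on $G$.
Grassmannian models and Hermitian matrix models with bounded spectrum are
covered. So is the $O(N)$ vector model, where the condition of [4, 5] that $N$
be exponentially large in $1/\lambda$ is replaced by $N\ge3$.

The quantity we follow through the scales is the stiffness, the second
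derivative of the free energy in an external gauge field. Gauge invariance
allows one to trade the current for an expression which is bilinear in currents
a distance $r$ apart. Up to boundary terms, the covariance of two such
expressions at different scales is minus the stiffness. The variance of each is
controlled by the square of the stiffness $\rho$ on shorter scales. Since $n$
random variables cannot all be strongly negatively correlated, $n$ scales lower
$\rho$ to $O(\rho^2/n)$. After $O(\beta)$ scales the stiffness is small in units
of the Killing form. In absolute units it may still be of order $N$, so that
percolation arguments cannot be started. We use instead a contraction in operator
norm, which gives decay with a high power. An expansion in observables of
growing support then turns the power into an exponential.

Sect.~2 contains the definitions and the Ward identity for the partition
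function. In Sect.~3 we decompose the volume into cells and derive the flow of
the stiffness. Sect.~4 contains the two iterations just mentioned and the proof
of exponential decay.

We end the introduction with a comparison to earlier work. The proofs of [4] and
[5] require $N>cst\,e^{50\pi/\lambda}$ and $N>cst\,e^{24\pi/\lambda}$
respectively (see the introduction of [5]). Polyakov's conjecture [2], that the
$O(N)$ model is massive at all temperatures for each fixed $N\ge3$, was recently
proven by OpenAI [6] and by Ding, Huang and Yang [7], and a short proof was given
by Li [8]. The rates obtained there depend on the unscaled coupling $N/\lambda$.
For instance the annulus estimate of [6] becomes effective at distances
$\exp(C(N/\lambda)^2)$, see [9]. They give no information at fixed $\lambda$ as
$N\to\infty$. For $O(4)$, which is (\ref{act}) with $SU(2)$, the exact
asymptotics of the mass is known, and for $O(3)$ so is the continuum limit [10].
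These results are much finer than (\ref{two}) for those two groups. For matrix
fields, the proofs of a mass gap uniform in $N$ that we know of use the
Bakry--\'Emery criterion and need $\lambda$ large [11]. An approach to the large
$N$ chiral model through concentration of measure is proposed in [12].

Several ideas used below are taken from this literature. That a positive square,
of fourth order in noncommuting rotations, bounds the stiffness is the key idea
of [6]. The use of periodicity in the twist angle also comes from there. The
stiffness is iterated through the scales for $O(4)$ in [10], and it is subdivided
over squares with pinned boundary in [8]. Our bilinear current is a localized
relative of L\"uscher's nonlocal charge [13]. Lemma~8 is a local Ward identity
in the sense of [14]. What we add is the renormalization step of Sect.~3, which
treats the whole Lie algebra at once and loses no factor of its dimension, and
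the argument of Sect.~4, which needs neither correlation inequalities nor a
cluster representation. We do not obtain the constant $4\pi$, the continuum
limit, or any statement on the singlet sector.

\section{Definition of the Models and Ward Identities}

Let $G$ be a compact connected Lie group with semisimple Lie algebra $\fg$. For
$X,Y\in\fg$ we set
\begin{equation}
(X,Y)=-\Tr(\ad X\,\ad Y),\qquad |X|=(X,X)^{1/2},\qquad \|X\|=\|\ad X\|_{\rm op}.
\end{equation}
Thus $|X|$ and $\|X\|$ are the Hilbert--Schmidt norm and the operator norm of the
same matrix. If $t_i$ is an orthonormal basis of $\fg$, then
$\sum_i(\ad t_i)^2=-1$, or equivalently
\begin{equation}\label{cas}
\sum_{i,j}(X,[t_i,t_j])\,[t_i,t_j]=X .
\end{equation}
The letters $C,c$ and the symbol $O(\cdot)$ refer to {\sl absolute constants}.
They never depend on $G$, on the model, or on the volume. Distances in $\Z^2$ are
taken in the maximum norm, and $\La_r(x)$ is the set of sites within distance $r$
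of $x$.

The spins $\sigma_x$ take values in a compact metric space on which $G$ acts
continuously, with a $G$-invariant probability measure $\nu$. Edges $e=(x,y)$ are
oriented so that $y-x$ is one of the unit vectors $e_1,e_2$. Each edge carries
an energy $V_e(\sigma_x,\sigma_y)$ with $V_e(gs,gs')=V_e(s,s')$. We assume that
$V_e(s,gs')$ is smooth in $g$, with derivatives continuous in $(s,s',g)$, and
that for some $\beta\ge1$ and all $e,s,s',X$
\begin{equation}\label{hyp}
\frac{d^2}{dt^2}\,V_e(s,e^{tX}s')\le\beta\,|X|^2 .
\end{equation}
Neither translation invariance nor a sign of the interaction is assumed. For
finite $\La\subset\Z^2$ we write $\E_\La$ for the expectation with weight
$\exp(-\sum_eV_e)\prod_{x\in\La}d\nu(\sigma_x)$. It is a function of the spins
outside $\La$, the boundary condition. A Gibbs state is a probability measure
with these conditional expectations.

In the following examples $\beta$ does not depend on $N$. Values below $1$ are
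to be replaced by $1$.
\begin{itemize}
\item[a)] The model (\ref{act}), with $G=SU(N)$ acting from the left. Up to a
constant $V_e=-(N/\lambda)\,{\rm Re}\Tr U_x^*U_y$. Since $|X|^2=2N\Tr X^*X$, we
may take $\beta=1/(2\lambda)$.
\item[b)] The vector model $V_e=-(N/\lambda)\,\sigma_x\cdot\sigma_y$ on $S^{N-1}$,
$N\ge3$, with $G=SO(N)$. Here $|X|^2=(N-2)\Tr X^TX$ and $\beta=3/(2\lambda)$.
\item[c)] Hermitian matrices with spectrum in $[-1,1]$, with $SU(N)$ acting by
conjugation and $V_e=-(N/\lambda)\Tr\sigma_x\sigma_y$. Here $\beta=2/\lambda$.
Taking $\nu$ supported on projectors gives $CP^{N-1}$ and the Grassmannians.
\end{itemize}

We call a finite-dimensional representation $\pi$ of $G$ on a normed space
{\sl admissible} if there is $c_\pi>0$ such that, for all $X$ and $v$,
\begin{equation}\label{adm}
\sum_i\pi(t_i)^2=-c_\pi,\qquad |\pi(X)v|\le2c_\pi\|X\|\,|v| .
\end{equation}

\stm{Lemma 1:} a) Let $\varphi$ be smooth on $G$, with
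$\frac{d^2}{dt^2}\varphi(e^{tX}g)\le\rho|X|^2$ for all $X,g$. Then its gradient
$s\in\fg$, defined by $(s,X)=\frac d{dt}\varphi(e^{tX}g)|_{t=0}$, satisfies
$\|s\|\le2\pi\rho$.\\
b) The adjoint representation with the norm $\|\cdot\|$ is admissible. So is any
finite multiple of a nontrivial irreducible unitary representation, with its
Hilbert norm.

\prf a) Take a Cartan subalgebra containing $s$, and identify its roots $\gamma$
with vectors, so that $\|s\|=\max_\gamma|(\gamma,s)|$. The coroot
$X=2\gamma/|\gamma|^2$ satisfies $e^{2\pi X}=1$. Taylor's formula for
$\varphi(e^{\pm tX}g)$ on $[0,2\pi]$ gives
$0\le\pm2\pi(s,X)+2\pi^2\rho|X|^2$. This is $|(\gamma,s)|\le2\pi\rho$.

b) For the adjoint representation $c_\pi=1$ and
$\|[X,Y]\|\le2\|X\|\|Y\|$. Now let $\pi$ have highest weight $\mu_0\neq0$, and
let $2\delta$ be the sum of the positive roots, so that
$c_\pi=(\mu_0,\mu_0+2\delta)$. We may assume that $X$ lies in the Cartan
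subalgebra. The eigenvalues of $\pi(X)$ are $i(\mu,X)$ with $\mu$ a weight, and
\[
|(\mu,X)|=\Bigl|\sum_\gamma(\mu,\gamma)(\gamma,X)\Bigr|
\le\|X\|\sum_\gamma|(\mu,\gamma)| .
\]
The last sum is convex and Weyl invariant in $\mu$. It is therefore at most its
value at $\mu_0$, which is $2(\mu_0,2\delta)\le2c_\pi$. \qed

A {\sl form} is a function on edges, with values in $\fg$ or, if we say scalar,
in $\R$. We write $|a|_2^2=\sum_e|a_e|^2$. A function $u$ on sites defines the
forms
\[
du(e)=u(y)-u(x),\qquad \bar u(e)=\tfrac12(u(x)+u(y)).
\]
Fix $\La$, a boundary condition, and a finite set $E$ of edges containing all
those which meet $\La$. For a form $A$, the external gauge field, put
\begin{equation}
Z(A)=\int\exp\Bigl(-\sum_{e\in E}V_e(\sigma_x,e^{A_e}\sigma_y)\Bigr)
\prod_{x\in\La}d\nu(\sigma_x).
\end{equation}
Let $p_e$ denote the gradient with respect to $A_e$. We regard it as a
$\fg$-valued variable with commuting components. For a form $a$ and a scalar form
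$\theta$ we set $p(a)=\sum_e(a_e,p_e)$ and $p[\theta]=\sum_e\theta_e\,p_e$. For a
polynomial $P$ in the $p_e$ we define
\begin{equation}
\av P=Z(0)^{-1}\,(PZ)(0),\qquad
H(a)=\av{p(a)}^2-\av{p(a)^2}=-\frac{d^2}{dt^2}\log Z(ta)\Big|_{t=0}.
\end{equation}
The quadratic form $H$ is the {\sl stiffness}. The {\sl current} $J_e(\sigma)\in\fg$
is minus the gradient of $V_e(\sigma_x,e^{A}\sigma_y)$ at $A=0$, and
$J[\theta]=\sum_e\theta_eJ_e$. If $P$ is affine in each $p_e$, then
$\av P=\E_\La P(J)$. By the invariance of $V_e$ and by Lemma~1,
\begin{equation}\label{Jb}
J_e(g\sigma)={\rm Ad}_g\,J_e(\sigma),\qquad \|J_e\|\le2\pi\beta .
\end{equation}

\stm{Lemma 2:} Let $u$ be a $\fg$-valued function supported in $\La$, and let
$R_u$ be the derivation of the polynomial algebra with
$R_u\,p(a)=p([a,\bar u])$. Then
\begin{equation}\label{ward}
\av{p(du)\,P}=-\av{R_uP}-\av{C_uP}.
\end{equation}
Here $C_uP$ is a sum over $e$ of terms which are linear in $du(e)$ and linear in
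a derivative of $P$ of order at least two with respect to $p_e$. In particular
$\av{p(du)}=0$, and $C_uP=0$ if $P$ is affine in each $p_e$.

\prf The substitution $\sigma_x\to e^{tu(x)}\sigma_x$ shows that $Z$ is unchanged
when $e^{A_e}$ is replaced by $e^{-tu(x)}e^{A_e}e^{tu(y)}$ on every edge. For
small $A$, the formula for the differential of the exponential map gives the
velocity of $A_e$ at $t=0$ as
\[
du(e)+[A_e,\bar u(e)]+\psi(\ad A_e)\,du(e),\qquad
\psi(z)=\tfrac z2\coth\tfrac z2-1=O(z^2).
\]
This vector field annihilates $Z$. Apply $P$ to that equation and set $A=0$. By
Leibniz' rule each factor $A_e$ becomes a derivative of $P$ with respect to
$p_e$, and the three terms give the three terms of (\ref{ward}). \qed

\section{Cell Decomposition and Bounds on the Stiffness}

A {\sl block} of side $\ell$ is a square $B=z+[0,\ell]^2$ with $z\in\Z^2$. Its
edges are those which start in $z+\{0,\dots,\ell-1\}^2$, so that the blocks of a
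grid partition the edges. Let $H_B$ be the stiffness for this edge set, with
$\La$ the set of interior sites of $B$. A form is constant if its value depends
only on the direction of the edge. We write $a_B$ for the orthogonal projection
of $a$ onto the constant forms on $B$.

\stm{Definition:} Let $0<\rho\le b$ and $b\ge\beta$. The model has the property
$(\ell,\rho,b)$ if for every block $B$ of side $\ell$, every boundary condition
and every form $a$ on $B$,
\begin{equation}\label{prop}
H_B(a)\le\cE_B(a):=\rho\,|a|_2^2+b\,|a-a_B|_2^2 .
\end{equation}

By (\ref{hyp}) the property $(1,\beta,\beta)$ holds. We are going to lower
$\rho$ at the expense of $\ell$ and $b$. Until the end of Proposition~6 we assume
the property $(\ell,\rho,b)$.

A {\sl cell decomposition} of $E$ is a partition into cells of two kinds: blocks
of side $\ell$ whose interior sites lie in $\La$, and single edges. For a single
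edge we put $\cE_e(a)=\beta|a_e|^2$, and $\cE$ denotes the sum over all cells.
The same formulae define $\cE$ on scalar forms, and we also write $\cE$ for the
associated bilinear form and symmetric matrix. Note that $\cE(a)\le2b|a|_2^2$.
We call a polynomial {\sl multi-affine} if it has degree at most one in the
variables of each cell. Its gradient $\nabla P$ in $p$ is a form with polynomial
entries; for example $\nabla p(a)=a$.

\stm{Lemma 3:} On multi-affine polynomials of degree at most two, the symmetric
bilinear form
\begin{equation}\label{cov}
\Cov(P,P')=\av{PP'}-\av P\av{P'}+\av{\cE(\nabla P,\nabla P')}
+\tfrac12\Tr\bigl(\nabla^2P\,\cE\,\nabla^2P'\,\cE\bigr)
\end{equation}
is positive semidefinite. In particular $H(a)\le\cE(a)$.

\prf Integrate out the interior spins of the blocks. Then $Z(A)$ is the integral,
over the remaining spins $\sigma$, of a product of factors $Z_\Delta(\sigma;A)$,
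one for each cell $\Delta$. By (\ref{hyp}) and (\ref{prop}) the matrix
${\rm Hess}\log Z_\Delta+\cE_\Delta$, taken at $A=0$, is nonnegative. Draw
$\sigma$ from its Gibbs distribution. Given $\sigma$, let $W_\Delta$ be
independent Gaussian forms with this covariance and with mean
${\rm grad}\log Z_\Delta$. Their conditional first and second moments are
${\rm grad}\,Z_\Delta/Z_\Delta$ and ${\rm Hess}\,Z_\Delta/Z_\Delta+\cE_\Delta$.

Let $D_\Delta=\cE_\Delta(\nabla,\nabla)$. For a polynomial $\Pi$ of degree at most
two in each cell it follows that
\[
\E\,\Pi(W)=\Bigl\langle\prod_\Delta(1+\tfrac12D_\Delta)\,\Pi\Bigr\rangle .
\]
Take $\Pi=PP'$. The terms with one factor $D_\Delta$ and with two such factors
give the last two terms of (\ref{cov}), and the others vanish. Hence (\ref{cov})
is the covariance of $P(W)$ and $P'(W)$. For $P=P'=p(a)$ it equals
$\cE(a)-H(a)$. \qed

A first consequence is a bound on mean currents in operator norm.

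\stm{Lemma 4:} If $u,v$ are scalar functions supported in $\La$, then
\begin{equation}
\|\E_\La J[\bar u\,dv]\|\le\cE(du)+\cE(dv).
\end{equation}

\prf Let $|X|=|Y|=1$ and $w=vX+uY$. Then
\[
[dw,\bar w]=(\bar u\,dv-\bar v\,du)[X,Y]=(2\bar u\,dv-d(uv))[X,Y].
\]
Write $s=\E_\La J[\bar u\,dv]$. Lemmas 3 and 2 give
\[
0\le\av{p(dw)^2}+\cE(dw)=-2(s,[X,Y])+\cE(dw).
\]
Now $\cE(dw)\le2\cE(du)+2\cE(dv)$, and the supremum of
$(s,[X,Y])=([s,X],Y)$ over $X,Y$ is $\|s\|$. \qed

We next introduce the bilinear currents. Let $k(x,y)=-k(y,x)$ be a $\fg$-valued
kernel supported in $\La\times\La$. Its restriction to edges is a form, which we
also call $k$. Let $K(e,e')$ be the kernel on pairs of edges obtained by applying
$d$ in both variables. Antisymmetry gives $K(e,e)=0$. We require that
\begin{equation}\label{sep}
K(e,e')=0\quad\mbox{whenever $e,e'$ belong to the same cell}.
\end{equation}
For a given form $a$, the polynomials
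\begin{equation}
Q_k=\sum_{e,e'}\bigl(K(e,e'),[p_e,p_{e'}]\bigr),\qquad P_k=Q_k+p(a-k)
\end{equation}
are then multi-affine. Their covariances will be expressed through
\begin{equation}
h(\theta,u)=\ad p[\theta\bar u]-\cE(\theta,du)\,{\bf 1},
\end{equation}
which is an operator on $\fg$, defined for a scalar form $\theta$ and a scalar
function $u$. For product kernels $K=(\theta\otimes\theta')T$ on edges and
$k'=(u\otimes u')T'$ on sites, with $T,T'\in\fg$, we set
\begin{equation}\label{Gam}
\Gamma(K,k')=2\,\Bigl\langle\Tr\bigl((\ad T')^t\;h(\theta',u')\;\ad T\;
h(\theta,u)^t\bigr)\Bigr\rangle ,
\end{equation}
and we extend $\Gamma$ bilinearly. For any two operators $h,h'$ on $\fg$,
\begin{equation}\label{HS}
\bigl|\Tr\bigl((\ad T')^t\,h'\,\ad T\,h^t\bigr)\bigr|
\le|T|\,|T'|\,\|h\|_{\rm op}\|h'\|_{\rm op}.
\end{equation}
This inequality is the reason why $\dim G$ does not enter our bounds.

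\stm{Lemma 5:} For two kernels $k,k'$ as above, both satisfying (\ref{sep}),
\begin{equation}\label{key}
\Cov(P_k,P_{k'})=-H(a)+\cE(a-k,a-k')+\Gamma(K,k').
\end{equation}

\prf For $I=(x,i)$ with $x\in\La$, let $u_I$ be the function equal to $t_i$ at
$x$ and to $0$ elsewhere. Let $f_\mu$ be the analogous basis of forms. Then
\[
Q_{k'}=\sum\kappa_{II'}\,p(du_I)\,p(du_{I'}),\qquad
Q_k=\sum q_{\mu\mu'}\,p(f_\mu)\,p(f_{\mu'}),
\]
where $\kappa_{(x,i)(y,j)}=(k'(x,y),[t_i,t_j])$ and
$q_{(e,i)(e',j)}=(K(e,e'),[t_i,t_j])$. Both matrices are symmetric. On each edge
$e$, the antisymmetry of $k'$ and (\ref{cas}) give
\begin{equation}\label{three}
\sum\kappa_{II'}\,du_I\otimes du_{I'}=0,\quad
\sum\kappa_{II'}\,\bar u_I\otimes\bar u_{I'}=0,\quad
\sum\kappa_{II'}\,[\bar u_I,du_{I'}]=k'(e).
\end{equation}

Let $P$ be affine in each $p_e$. Apply Lemma 2 with $u=u_I$ to $p(du_{I'})P$. The
correction terms are bilinear in $du_I(e)$ and $du_{I'}(e)$, so they cancel by
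the first identity in (\ref{three}). Using the third identity, and then Lemma 2
for $R_{u_I}P$, we obtain
\begin{align}
\av{Q_{k'}P}&=-\sum\kappa_{II'}\bigl\langle p([du_{I'},\bar u_I])\,P
+p(du_{I'})\,R_{u_I}P\bigr\rangle\nonumber\\
&=\av{p(k')P}+\sum\kappa_{II'}\av{R_{u_{I'}}R_{u_I}P}.\label{QP}
\end{align}
By the second identity in (\ref{three}), the terms in which both derivations act
on the same factor of $P$ cancel. So the last sum vanishes if $P$ has degree at
most one. The same holds with $k$ in place of $k'$. It follows that
$\av{P_k}=\av{P_{k'}}=\av{p(a)}$ and that
\[
\av{P_kP_{k'}}=\av{p(a)^2}+2\sum q_{\mu\mu'}\kappa_{II'}
\av{p([f_\mu,\bar u_I])\,p([f_{\mu'},\bar u_{I'}])}.
\]
The entries of $\nabla Q_k$ and $\nabla Q_{k'}$ are of the form $p(du)$, and so
have mean zero. Hence, by Lemma 2 once more,
\begin{align*}
\av{\cE(\nabla P_k,\nabla P_{k'})}&=\cE(a-k,a-k')
+4\sum q_{\mu\mu'}\kappa_{II'}\,\cE(f_\mu,du_I)\av{p(f_{\mu'})p(du_{I'})}\\
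&=\cE(a-k,a-k')
-4\sum q_{\mu\mu'}\kappa_{II'}\,\cE(f_\mu,du_I)\av{p([f_{\mu'},\bar u_{I'}])}.
\end{align*}
The trace in (\ref{cov}) contributes
$2\sum q_{\mu\mu'}\kappa_{II'}\,\cE(f_\mu,du_I)\,\cE(f_{\mu'},du_{I'})$. The three
sums combine to
\[
2\sum q_{\mu\mu'}\kappa_{II'}\av{h_{\mu I}\,h_{\mu'I'}},\qquad
h_{\mu I}=p([f_\mu,\bar u_I])-\cE(f_\mu,du_I).
\]
This is $\Gamma(K,k')$, because
$(h(\theta,u)t_i,t_j)=p([\theta t_i,\bar ut_j])-\cE(\theta t_i,du\,t_j)$. \qed

We can now perform one renormalization step.

\stm{Proposition 6:} Let $M=b^2/\rho$. The property $(\ell,\rho,b)$ implies the
property $(L,\rho/2,4b)$ for some $L\le e^{C(1+\rho)}M^2\,\ell$.

\prf Note that $M\ge1$ and $M\ge b/\rho$. We use the scales
\[
r_1=10^6\lceil M\rceil\,\ell,\qquad r_j=100^{\,j-1}r_1\quad(j\le n).
\]
The number $n$ and the side $L$, a multiple of $r_n$, will be fixed at the end.
Let $B=[0,L]^2$, with any boundary condition, and let $a$ be a form on $B$. We
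identify $a_B$ with a linear map $\alpha:\R^2\to\fg$ and put
$|\alpha|^2=|\alpha(e_1)|^2+|\alpha(e_2)|^2$. Then $L^2|\alpha|^2\le|a|_2^2$.
Within this proof distances are Euclidean. As cells we take the blocks of the
grid $\ell\Z^2$ whose distance from $\partial B$ is at least $r_n$. All other
edges of $B$ are single cells.

\medskip\noindent{\sl i) The kernels.} Let $\delta_1,\dots,\delta_4$ be the
distances to the four sides of $B$, and let $\delta$ be their minimum. For
$r\in\{r_1,\dots,r_n\}$ define
\[
w_r=\Bigl(\frac1r+\sum_{i=1}^4\frac1{\delta_i}\Bigr)^{-1}.
\]
Then $\frac15\min(r,\delta)\le w_r\le\min(r,\delta)$, $|\nabla w_r|\le1$, and
$|\partial^jw_r|\le C_jw_r^{1-j}$. Fix a smooth function $\varphi$ with values in
$[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
\begin{equation}
k_r(x,y)=\varphi\Bigl(\frac{|x-y|}{w_r((x+y)/2)}\Bigr)\,\alpha(y-x)
\end{equation}
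for $x,y$ in the interior of $B$, and $k_r=0$ otherwise. This kernel is
antisymmetric, and for $x\neq y$ in the interior
\begin{equation}\label{der}
|\partial^jk_r(x,y)|\le C_j\,|\alpha|\,|x-y|^{1-j}.
\end{equation}
On edges $|k_r(e)|\le|\alpha|$, and $k_r(e)=a_B(e)$ at distance at least $10$
from $\partial B$.

The kernel $\alpha(y-x)$ is annihilated by $d\otimes d$. On a block cell we have
$w_r\ge r/5\ge4\ell$, so $\varphi=1$ there and (\ref{sep}) holds. More generally,
let $z,z'$ be the midpoints of $e,e'$. If $K_r(e,e')\ne0$, then the factor
$\varphi$ is neither $1$ nor $0$ on all four pairs of endpoints. As $w_r$ is
$1$-Lipschitz, this implies $|z-z'|\le2w_r(z)+3$, and for $w_r(z)\ge10$
\begin{equation}\label{supp}
\tfrac14w_r(z)\le|z-z'|\le3w_r(z),\qquad
\tfrac14w_r(z)\le w_r(z')\le4w_r(z).
\end{equation}

\medskip\noindent{\sl ii) A local bound.} Let $D$ be a square of side $s\ge10$.
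We denote its concentric dilates by $2D,3D,\dots$, and we assume $5D\subset B$.
If $D$ meets a block cell we also assume $s\ge10M\ell$. Call a function
{\sl normalized} if its derivatives of order $j=0,1,2$ are bounded by $s^{-j}$.
Let $u$ be normalized on $2D$. Let $\theta$ be a scalar form whose values on
horizontal edges, and on vertical edges, are normalized functions of the midpoint
supported in $D$. With $\La$ the set of sites of $4D$ and an arbitrary boundary
condition, we claim that
\begin{equation}\label{loc}
\bigl\|\ad\E_\La J[\theta\bar u]-\cE(\theta,du){\bf 1}\bigr\|_{\rm op}\le
\begin{cases}C\rho s&\mbox{if $5D$ is covered by block cells,}\\
Cbs&\mbox{in any case.}\end{cases}
\end{equation}

The cells which meet $D$ lie in $2D$. On them $\cE(\theta)\le Cbs^2$ and
$\cE(du)\le Cb$. On a block $B'$ of side $\ell$ we have
$|\theta-\theta_{B'}|\le C\ell/s$ and $|du-(du)_{B'}|\le C\ell/s^2$ pointwise. In
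the first case of (\ref{loc}) we may therefore replace $b$ by
$\rho+b\ell^2/s^2\le2\rho$. The Schwarz inequality now bounds $\cE(\theta,du)$ as
claimed.

For the mean current we may assume that $\theta$ lives on horizontal edges. Let
$u_1=\theta u$, the product of the two functions on $\R^2$. Let $v$ be $s^{-1}$
times the horizontal coordinate, measured from the centre of $D$, multiplied by a
smooth cutoff equal to $1$ on $2D$ and supported in $3D$. Then
\[
\theta\bar u=s\,\bar u_1\,dv+O(s^{-2}),
\]
and the error lives on $O(s^2)$ edges. By (\ref{Jb}) it contributes $O(\beta)$,
and in the first case $\beta\le\rho M\le\rho s$. To the main term we apply
Lemma~4 in the volume $4D$. With single edges as cells this gives $C\beta s$. In
the first case we use as cells the blocks contained in $4D$, together with the
remaining single edges. Both $u_1$ and $v$ are normalized up to a constant, so
$\cE(du_1)+\cE(dv)\le C\rho$ as before. This proves (\ref{loc}).

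\medskip\noindent{\sl iii) The bound on $\Gamma$.} We show that for $r\ge r'$
\begin{equation}\label{Gb}
|\Gamma(K_r,k_{r'})|\le C|\alpha|^2\bigl({\bf 1}_{r=r'}\,\rho^2L^2+b^2Lr_n\bigr).
\end{equation}
Take a Whitney covering of the interior of $B$, with bounded overlap, by squares
$D$ whose sides satisfy $10^{-4}w_r\le s_D\le10^{-3}w_r$ on $D$. Take a partition
of unity $\chi_D$ supported in $\frac9{10}D$, with
$|\partial^j\chi_D|\le C_js_D^{-j}$. Write $K_r$ as the sum of the pieces
$\chi_D(z)\chi_{D'}(z')K_r$.

The pieces with $s_D<10$ or $s_{D'}<10$ live on $O(L)$ pairs of distinct edges,
at bounded distance from each other and from $\partial B$. These edges are single
cells, and $K_r$ and $k_{r'}$ are $O(|\alpha|)$ there. By (\ref{Jb}) and
(\ref{HS}) they contribute at most $C\beta^2|\alpha|^2L$.

Consider any other nonzero piece, and put $s=s_D$. By (\ref{supp}), $s_{D'}$ is
comparable to $s$, and the distance between $5D$ and $5D'$ lies between $w_r/5$
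and $4w_r$, with $w_r$ taken on $D$. In particular each $D$ has boundedly many
partners $D'$. The assumptions of ii) hold for $D$ and $D'$, since
$w_r\ge r_1/5$ on block cells. The contribution of the piece to $\Gamma$ involves
$k_{r'}$ only on $2D\times2D'$.

Both $K_r$ and $k_{r'}$ are linear combinations of $\alpha(e_1)$ and
$\alpha(e_2)$ with scalar coefficients. For fixed directions of $e,e'$ we view
the coefficients of $K_r$ as smooth functions of $(z,z')$. By (\ref{der}), their
derivatives of order $j$ on $3D\times3D'$ are at most $C_js^{-1-j}$, and those of
the coefficients of $k_{r'}$ are at most $C_js^{1-j}$. Expand in Fourier series,
after multiplying by smooth cutoffs. The coefficients of the piece, and those of
$k_{r'}$ on $2D\times2D'$, take the form
\[
s^{-1}\sum_i\eta_i\,\theta_i\otimes\theta_i'\qquad\mbox{and}\qquad
s\sum_j\eta'_j\,u_j\otimes u_j',\qquad \sum_i|\eta_i|+\sum_j|\eta_j'|\le C .
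\]
Here $\theta_i,u_j$ are as in ii) for $D$, and $\theta_i',u_j'$ are as in ii) for
$D'$.

The factors $h(\theta_i,u_j)$ and $h(\theta'_i,u'_j)$ in (\ref{Gam}) involve
disjoint sets of edges. So the bracket is a Gibbs expectation, with $p$ replaced
by $J$. Given the spins outside $4D\cup4D'$, the two factors are independent, and
their conditional means are bounded by (\ref{loc}). By (\ref{HS}) the piece
contributes at most $Cb^2|\alpha|^2s^2$. The squares $D$ within distance $10r_n$
of $\partial B$ have total area $O(Lr_n)$, and they give the second term of
(\ref{Gb}).

For the remaining $D$, both $5D$ and $5D'$ are covered by block cells, and the
bound improves to $C\rho^2|\alpha|^2s^2$. For $r=r'$ this gives the first term of
(\ref{Gb}). For $r\ge100r'$ the distance between $5D$ and $5D'$ is at least
$r/25>r'$. Then $k_{r'}$ vanishes on $2D\times2D'$, and the contribution is zero.

\medskip\noindent{\sl iv) Conclusion.} Let $P$ be the average of the $n$
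polynomials $P_{k_{r_j}}$, and let $k$ be the average of the forms $k_{r_j}$. We
have $\Cov(P,P)\ge0$ by Lemma 3. Since $\Cov$ is symmetric, we may apply
(\ref{key}) to each pair with the larger scale in the first place. With
(\ref{Gb}) this gives
\[
H_B(a)\le\cE(a-k)+C|\alpha|^2L^2\Bigl(\frac{\rho^2}n+\frac{b^2r_n}L\Bigr).
\]
Moreover $\cE(a-k)\le4b|a-a_B|_2^2+4b|a_B-k|_2^2$, and
$|a_B-k|_2^2\le CL|\alpha|^2$. Hence
\begin{equation}
H_B(a)\le C_1\Bigl(\frac{\rho^2}n+\frac{b^2r_n}L\Bigr)|a|_2^2+4b\,|a-a_B|_2^2
\end{equation}
with an absolute constant $C_1\ge1$. We choose $n=\lceil4C_1\rho\rceil$ and
$L=\lceil4C_1M\rceil\,r_n$. The argument applies to every translate of $B$. \qed

The number of scales needed to halve $\rho$ is proportional to $\rho$, up to
logarithms. Summing a geometric series therefore gives the scale predicted by
asymptotic freedom, apart from the constant.

\stm{Proposition 7:} For $0<\varepsilon<1$ there is $C_\varepsilon$, depending
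only on $\varepsilon$, such that the property $(\ell,\rho,b)$ holds with
$\rho\le\varepsilon$ and $\ell,b\le e^{C_\varepsilon\beta}$.

\prf Start from $(1,\beta,\beta)$ and apply Proposition 6 a total of
$q=\lceil\log_2(\beta/\varepsilon)\rceil$ times. After $j$ steps
$\rho=2^{-j}\beta$, $b=4^j\beta$ and $M=32^j\beta$. At the end
\[
\log\ell\le\sum_{j<q}\bigl(C(1+2^{-j}\beta)+2\log(32^j\beta)\bigr)
\le C(\beta+q^2+q\log\beta)\le C_\varepsilon\beta ,
\]
and $b=4^q\beta\le4\beta^3/\varepsilon^2$. \qed

\section{The Iterations, Proof of Mass Generation}

\subsection{The Contraction across an Annulus}

Let $\pi$ be admissible. A {\sl $\pi$-observable} with support $Y$ is a bounded
measurable function $F$ of the spins in the finite set $Y$, with values in the
space of $\pi$, such that $F(g\sigma)=\pi(g)F(\sigma)$. Then $\E_\La F$ is again a
$\pi$-observable, as a function of the spins outside $\La$. The current $J_e$ is
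an observable for the adjoint representation.

\stm{Lemma 8:} Let $F$ be a $\pi$-observable with support $Y$. If the scalar
function $u$ is supported in $\La$ and equals $1$ on $Y$, then
\begin{equation}\label{wardF}
\E_\La F=c_\pi^{-1}\,\E_\La\bigl[\pi(J[du])\,F\bigr].
\end{equation}

\prf Substitute $\sigma_x\to e^{tu(x)X}\sigma_x$ in the integral of $F$. This
multiplies $F$ by $\pi(e^{tX})$ and inserts the gauge field $t\,du\,X$.
Differentiating at $t=0$ gives $\pi(X)\E_\La F+\E_\La[(J[du],X)F]=0$. Put
$X=t_i$, multiply by $\pi(t_i)$ and sum over $i$. \qed

We measure the influence of the boundary by the mean current. For integers
$s\ge1$ define
\begin{equation}
\zeta(s)=\sup\|\E_{\La_s(y)}J_e\| ,
\end{equation}
where the supremum is over all edges $e$, both endpoints $y$ of $e$, and all
boundary conditions. This function is nonincreasing, and $\zeta\le2\pi\beta$.

\stm{Proposition 9:} For all $s\ge e^{C\beta}$ we have $\zeta(s)\le s^{-500}$.

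\prf Take $(\ell,\rho,b)$ from Proposition 7, with $\varepsilon$ to be fixed
below, and let $R\ge R_0=\lceil10\ell\sqrt{b/\varepsilon}\,\rceil$ be an integer.
All boxes are centred at $y$. Let $u(x)=u_0((x-y)/R)$, where $u_0$ is a fixed
smooth function equal to $1$ on $[-2,2]^2$ and supported in $[-3,3]^2$.

Consider the annulus $\La'=\La_{4R}\setminus\La_R$. As cells we take the blocks
of the grid $\ell\Z^2$ contained in $\La'$, and single edges elsewhere. These
blocks cover the support of $du$. By Lemma 3, for any boundary condition,
\[
H(du\,X)\le\cE(du)\,|X|^2\le C(\rho+b\ell^2/R^2)|X|^2\le C\varepsilon|X|^2 .
\]
Let $\varphi(g)$ be minus the logarithm of the partition function of $\La'$ when
all spins in $\La_R$ are rotated by $g$. By the substitution used in Lemma~8, a
further rotation by $e^{tX}$ is equivalent to the gauge field $t\,du\,X$. Thus
Lemma~1\,a) applies to $\varphi$, with $\rho$ replaced by $C\varepsilon$. The
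gradient of $\varphi$ at $g=1$ is $-\hat J$, where $\hat J=\E_{\La'}J[du]$. So
$\|\hat J\|\le C\varepsilon$ for all boundary conditions.

Now let $F$ be an adjoint observable with support in $\La_R$. In (\ref{wardF}),
with $\La=\La_{4R}$, we may integrate first over the spins in $\La'$. This gives
\[
\E_{\La_{4R}}F=\E_{\La_{4R}}\,[\hat J,F],\qquad
\sup\|\E_{\La_{4R}}F\|\le C_2\,\varepsilon\,\sup\|F\| .
\]
The observable $\E_{\La_{4R}}F$ has support in $\La_{5R}$, so the step can be
repeated with $5R$ in place of $R$. Fix $\varepsilon$ so that
$C_2\varepsilon\le5^{-1000}$. Then $R_0\le e^{C\beta}$. Starting from $F=J_e$ we
find $\zeta(5^iR_0)\le2\pi\beta\,5^{-1000i}$, and therefore
$\zeta(s)\le2\pi\beta\,(5R_0/s)^{1000}$ for $s\ge R_0$. This is at most
$s^{-500}$ if $s\ge(10\pi\beta R_0)^2$. \qed

\subsection{The Expansion in Growing Supports}

We now use (\ref{wardF}) with $u$ the characteristic function of a neighbourhood
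of $Y$. Each boundary edge of this neighbourhood produces a current, which we
average over a box disjoint from $Y$. The result is a sum of observables with
smaller norm and larger support. If all boxes had the same size, the number of
terms would grow factorially under iteration. We avoid this by using larger boxes
around those points of $Y$ which lag behind on the way to the boundary.

Fix an integer $\xi\ge2e^{16}$ and a finite volume $\La$. Let $d(x)$ be the
distance from $x$ to the complement of $\La$. For nonempty $Y\subset\La$ put
\begin{equation}
\Theta(Y)=e^{16}\sum_{x\in Y}e^{-d(x)/\xi}.
\end{equation}

\stm{Lemma 10:} Suppose that
\begin{equation}\label{ind}
\zeta(s)\le\xi^{-193}\,e^{-32(s+1)/\xi}
\end{equation}
for all integers $s$ with $\xi\le s\le\frac1{16}\max d$. Then for every admissible
$\pi$ and every $\pi$-observable $F$ with support $Y\subset\La$,
\begin{equation}\label{goal}
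|\E_\La F|\le\Theta(Y)^{64}\;\E_\La|F| .
\end{equation}

\prf The claim is trivial if $\Theta(Y)\ge1$, which includes the case $Y=\La$. We
argue by downward induction on $|Y|$. Let $\Theta=\Theta(Y)<1$, and put
$\tau(x)=d(x)+\xi\log\Theta$. Then $\tau$ is $1$-Lipschitz, and
\begin{equation}\label{tau}
\sum_{x\in Y}e^{-\tau(x)/\xi}=e^{-16},\qquad
16\xi\le\tau(x)<d(x)\quad\mbox{for }x\in Y .
\end{equation}
Let $\Omega\subset\La$ be the union of the boxes $\La_{\tau(x)/8}(x)$, $x\in Y$.
Lemma 8, with $u$ the characteristic function of $\Omega$, gives
\begin{equation}\label{step}
\E_\La F=\sum_e\pm\,c_\pi^{-1}\,\E_\La[\pi(J_e)F],
\end{equation}
where $e$ runs over the edges with exactly one endpoint in $\Omega$.

Assign to each such edge a point $x\in Y$ whose box contains this endpoint, and
write $\tau=\tau(x)$. At most $4(\tau/4+1)\le2\tau$ edges are assigned to $x$. Let
$y\notin\Omega$ be the other endpoint of $e$, so that $|x-y|\le\tau/8+1$. For
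every $x'\in Y$,
\[
8|y-x'|>\tau(x')\ge\tau-(\tau/8+1)-|y-x'| .
\]
Hence $|y-x'|>\tau/16$. With $s=\lfloor\tau/16\rfloor\ge\xi$, the box $\La_s(y)$
is disjoint from $Y$, and $\La_{s+1}(y)\subset\La_{\tau/4}(x)\subset\La$. In
(\ref{step}) we may therefore replace $J_e$ by $\hat J_e=\E_{\La_s(y)}J_e$.

The function $F_e=c_\pi^{-1}\pi(\hat J_e)F$ is a $\pi$-observable with support
$Y_x=Y\cup\La_{\tau/4}(x)$. This set contains $y$, so it is strictly larger than
$Y$. By (\ref{adm}) and (\ref{ind}),
\[
|F_e|\le2\zeta(s)\,|F|\le2\,\xi^{-193}e^{-2\tau/\xi}\,|F| .
\]
The box $\La_{\tau/4}(x)$ has at most $\tau^2$ sites, and
$e^{-d(x)/\xi}=\Theta e^{-\tau/\xi}$. Since $t^2e^{-3t/4}\le1$ for $t\ge0$,
\[
\Theta(Y_x)\le\Theta\bigl(1+e^{16}\tau^2e^{-3\tau/(4\xi)}\bigr)
\le\Theta\,(1+e^{16}\xi^2)\le\xi^3\Theta .
\]
Apply the induction hypothesis to each $F_e$. This gives
\[
|\E_\La F|\le\Theta^{64}\,\E_\La|F|\;\sum_{x\in Y}
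4\,\frac{\tau(x)}\xi\,e^{-2\tau(x)/\xi}.
\]
By (\ref{tau}) the sum is at most $4e^{-16}<1$. \qed

The rate $64/\xi$ in (\ref{goal}) exceeds the rate $32/\xi$ assumed in
(\ref{ind}). This allows us to remove the assumption.

\stm{Proposition 11:} Let $\xi\ge\max(2e^{16},2\pi\beta)$ be an integer with
$\zeta(\xi)\le\xi^{-500}$. Then (\ref{ind}) holds for all $s\ge\xi$.

\prf For $\xi\le s\le9\xi\log\xi$ the right side of (\ref{ind}) is at least
$\xi^{-482}$, while $\zeta(s)\le\zeta(\xi)\le\xi^{-500}$. For larger $s$ we use
induction on $s$. In the volume $\La=\La_s(y)$ we have
$\frac1{16}\max d=(s+1)/16<s$, so Lemma 10 is available. Apply it to $F=J_e$,
with $Y$ the two endpoints of $e$. Since
$\Theta(Y)\le2e^{16}e^{-s/\xi}\le\xi e^{-s/\xi}$ and $\|J_e\|\le\xi$, we obtain
$\zeta(s)\le\xi^{65}e^{-64s/\xi}$. This implies (\ref{ind}) whenever
$32(s-1)\ge258\,\xi\log\xi$, which holds for $s\ge9\xi\log\xi$. \qed

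\subsection{The Decay of the Correlations}

\stm{Theorem:} There is an absolute constant $C$ with the following property. Let
$G$ be any compact connected semisimple Lie group, let the model satisfy
(\ref{hyp}) with $\beta\ge1$, and put $\xi=e^{C\beta}$.\\
a) For every finite $\La$, every boundary condition, every admissible $\pi$ and
every $\pi$-observable $F$ with support $Y\subset\La$,
\begin{equation}\label{thma}
|\E_\La F|\le e^{16}\sum_{x\in Y}e^{-{\rm dist}(x,\La^c)/\xi}\;\E_\La|F| .
\end{equation}
b) Let $\omega$ be a Gibbs state. Let $f\in L^2(\omega)$ depend on the spins in a
finite set $Y$, with $\int_Gf(g\sigma)\,dg=0$. Let $f'\in L^2(\omega)$ depend on
spins at distance at least $d\ge1$ from $Y$. Then
\begin{equation}\label{thmb}
|\omega(ff')|\le e^{16}\,|Y|\,e^{-d/\xi}\,\|f\|_{L^2(\omega)}\|f'\|_{L^2(\omega)} .
\end{equation}

\noindent{\sl Remarks:} In a translation invariant and reflection positive state,
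b) says that the Hamiltonian is at least $1/\xi$ on the orthogonal complement of
the $G$-invariant vectors. Invariant observables have to be excluded. For the
$U(N)$ model the determinant is such an observable, and it is expected to be
massless at weak coupling. For $SU(N)$ there is evidence of a phase transition in
the energy at $N=\infty$ [15]. Since $V_e=0$ is allowed, free boundary conditions
on arbitrary subgraphs are included.

\prf a) By Proposition 9 there is an integer $\xi\le e^{C\beta}$ which satisfies
the assumptions of Proposition 11. So Lemma 10 applies in every finite volume,
and $|\E_\La F|\le\min(1,\Theta^{64})\,\E_\La|F|\le\Theta\,\E_\La|F|$. The bound
persists if $\xi$ is increased.

b) Suppose first that $f$ is bounded and lies in a nontrivial isotypic component
for the action of $G$. Let $F(\sigma)$ be the function $g\mapsto f(g^{-1}\sigma)$.
It takes values in an isotypic subspace of $L^2(G)$, which is admissible by
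Lemma~1, and it is an observable for the left regular representation. Letting
$\La\uparrow\Z^2$ in (\ref{thma}) gives $\omega(F)=0$, and hence $\omega(f)=0$. By
the Peter--Weyl theorem $\omega$ is therefore $G$-invariant.

Now take $\La=\{x:{\rm dist}(x,Y)<d\}$. Square (\ref{thma}), use the Schwarz
inequality, and integrate with respect to $\omega$. Since $\omega$ is invariant
and $\E_\La$ commutes with $G$, the result is
\[
\|\E_\La f\|_{L^2(\omega)}\le e^{16}|Y|e^{-d/\xi}\,\|f\|_{L^2(\omega)} .
\]
Different isotypic components are orthogonal and are preserved by $\E_\La$. So
this bound extends to every $f$ as in b). Finally
$\omega(ff')=\omega(f'\,\E_\La f)$. \qed

We return to the chiral model (\ref{act}). Let $\omega$ be a limit of periodic
states on even square tori, and put
\[
S_2(x)=\frac1N\,{\rm Re}\;\omega(\Tr U_0^*U_x),\qquad
m=-\lim_{n\to\infty}\frac1n\log S_2(ne_1).
\]
For $N=\infty$ we let $S_2$ be any pointwise limit of these functions along a
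sequence $N\to\infty$ at fixed $\lambda$. Such limits exist since $|S_2|\le1$. We
use two standard consequences of reflection positivity [16]. First, $S_2(ne_1)$
is the $n$-th moment of a probability measure on $[0,1]$, and
$|S_2(x)|\le S_2(|x|e_1)$. Hence $m$ exists and $|S_2(x)|\le e^{-m|x|}$. Second,
the Fourier transform obeys the infrared bound
\begin{equation}\label{ir}
\hat S_2(q)\le\frac{\lambda}{2-\cos q_1-\cos q_2}\qquad(q\neq0).
\end{equation}
Both statements pass to the limit $N\to\infty$.

\stm{Corollary:} The bound (\ref{main}) holds for all $\lambda>0$, all $N\ge2$
and all Gibbs states of (\ref{act}). Hence $m\ge e^{-C(1+1/\lambda)}$ for
$2\le N\le\infty$. There is an absolute $\lambda_0>0$ such that (\ref{two}) holds
for $\lambda\le\lambda_0$.

\prf We use example a) of Sect.~2. For a unit vector $v\in\mathbb C^N$ the
function $F=U_xv$ is an observable for the fundamental representation, and
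$|F|=1$. For $x\ne y$ apply (\ref{thma}) in $\La=\La_{|x-y|-1}(x)$. This gives
$\|\E_\La U_x\|_{\rm op}\le e^{16}e^{-|x-y|/\xi}$. As $y\notin\La$ and $U_y$ is
unitary, (\ref{main}) follows. Its constants do not depend on $N$, so it also
holds for $S_2$ at $N=\infty$. This proves the lower bound on $m$.

For the upper bound put $m_1=\min(m,1)$. Then $\hat S_2\le Cm_1^{-2}$. In the sum
rule $1=S_2(0)=(2\pi)^{-2}\int\hat S_2(q)\,d^2q$ we use this bound for
$|q|\le cm_1$, with $c$ so small that the contribution is at most $\frac12$.
Elsewhere we use (\ref{ir}). The result is
$\frac12\le C\lambda\log(C/m_1)$, that is $m_1\le Ce^{-c/\lambda}$. For small
$\lambda$ this gives (\ref{two}), after decreasing $c$. \qed

\bigskip\noindent{\bf References}
\begin{itemize}
\item[{[1]}] G.~'t Hooft: A planar diagram theory for strong interactions,
Nucl.~Phys. {\bf B72} (1974) 461--473.
\item[{[2]}] A.M.~Polyakov: Interaction of Goldstone particles in two dimensions,
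Phys.~Lett. {\bf B59} (1975) 79--81; Gauge Fields and Strings, Harwood (1987).
\item[{[3]}] J.~Balog, S.~Naik, F.~Niedermayer, P.~Weisz: Exact mass gap of the
chiral $SU(n)\times SU(n)$ model, Phys.~Rev.~Lett. {\bf 69} (1992) 873--876.
P.~Rossi, E.~Vicari: Two dimensional $SU(N)\times SU(N)$ chiral models on the
lattice, arXiv:hep-lat/9307014.
\item[{[4]}] A.~Kupiainen: On the $1/n$ expansion, Commun.~Math.~Phys. {\bf 73}
(1980) 273--294.
\item[{[5]}] Ch.~Kopper: Mass generation in the large $N$-nonlinear
$\sigma$-model, Commun.~Math.~Phys. {\bf 202} (1999) 89--126.
\item[{[6]}] OpenAI: Exponential decay in two-dimensional classical $O(n)$
models, preprint (2026), github.com/openai/math.
\item[{[7]}] J.~Ding, F.~Huang, P.~Yang: Exponential decay for the
two-dimensional Heisenberg model, arXiv:2611.04908.
\item[{[8]}] R.~Li: A short proof of exponential decay in two-dimensional $O(N)$
models, arXiv:2612.44513.
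\item[{[9]}] Y.R.~Pei: The massive phase of the two-dimensional Heisenberg model
is stable under small anisotropy, arXiv:2611.01532.
\item[{[10]}] OpenAI: Sharp mass bounds for the two-dimensional $O(4)$ model;
Exact mass asymptotics for the two-dimensional $O(4)$ lattice model; The
canonical massive continuum limit of the two-dimensional $O(3)$ model, preprints
(2026), github.com/openai/math.
\item[{[11]}] H.~Shen, R.~Zhu, X.~Zhu: A stochastic analysis approach to lattice
Yang--Mills at strong coupling, arXiv:2204.12737; Langevin dynamics of lattice
Yang--Mills--Higgs and applications, arXiv:2401.13299. S.~Cao, R.~Nissim,
S.~Sheffield: Dynamical approach to area law for lattice Yang--Mills, preprint
(2025).
\item[{[12]}] T.~Tlas: A concentration of measure phenomenon in the principal
chiral model, arXiv:2603.27700.
\item[{[13]}] M.~L\"uscher: Quantum non-local charges and absence of particle
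production in the two-dimensional non-linear $\sigma$-model, Nucl.~Phys.
{\bf B135} (1978) 1--19.
\item[{[14]}] W.~Driessler, L.~Landau, J.F.~Perez: Estimates of critical lengths
and critical temperatures for classical and quantum lattice systems,
J.~Stat.~Phys. {\bf 20} (1979) 123--162. M.~Aizenman, B.~Simon: Local Ward
identities and the decay of correlations in ferromagnets, Commun.~Math.~Phys.
{\bf 77} (1980) 137--143.
\item[{[15]}] M.~Campostrini, P.~Rossi, E.~Vicari: Large-$N$ phase transition in
lattice 2-d principal chiral models, arXiv:hep-lat/9412102.
A.~Gonz\'alez-Arroyo, M.~Okawa: The two-dimensional twisted reduced principal
chiral model revisited, arXiv:1806.01747.
\item[{[16]}] J.~Fr\"ohlich, B.~Simon, T.~Spencer: Infrared bounds, phase
transitions and continuous symmetry breaking, Commun.~Math.~Phys. {\bf 50} (1976)
79--95. J.~Fr\"ohlich, R.~Israel, E.H.~Lieb, B.~Simon: Phase transitions and
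reflection positivity I, Commun.~Math.~Phys. {\bf 62} (1978) 1--34.
\end{itemize}
\end{document}
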